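\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{notation}{Notation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\ud}{\mathrm{d}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\val}{val}

\begin{document}

\title[Algebraic Radon Transforms]{$L^p$ Improving for Algebraic Radon Transforms over Finite Fields and Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Lebesgue space mapping properties of a generalised Radon transform are well understood when the transform and its adjoint both average over curves. In this paper the problem is solved over finite fields for every transform defined by polynomial maps. There is no restriction on dimension, codimension or curvature, and all endpoints are included: an estimate holds if and only if it holds for characteristic functions of subvarieties. The same is true of multilinear forms of Brascamp--Lieb type and, up to an $\varepsilon$-loss, over fields of power series with large residue field. Quasi-extremals are shown to concentrate on varieties of bounded degree, and for convolution operators it suffices to test on linear subspaces. The main tool is a discrete analogue of Guth's visibility lemma which produces subvarieties rather than directions.
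\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $P$ be a polynomial curve in $\R^d$, $d\ge2$, and consider the averages over its translates and dilates,
\[
Af(x,r):=\int_0^1 f(x-rP(t))\,\ud t,\qquad (x,r)\in\R^d\times[1,2].
\]
For the moment curve, Hickman \cite{H} proved that, apart possibly from one endpoint, $A$ maps $L^p$ to $L^q$ precisely when $p\le q$,
\begin{equation}\label{sides}
\frac1q\ge\frac{d-1}{d+1}\,\frac1p,\qquad \frac1q\ge\frac{d}{d-1}\,\frac1p-\frac1{d-1}
\end{equation}
and
\begin{equation}\label{knapp}
\frac1p-\frac1q\le\frac{2}{d(d+1)}.
\end{equation}
Pairing $Af$ with a second function gives a form of the type
\begin{equation}\label{form}
\int_M\prod_{i=1}^m f_i(\pi_i(z))\,\ud z,
\end{equation}
with $m=2$, $\pi_1(x,r,t)=x-rP(t)$ and $\pi_2(x,r,t)=(x,r)$. The general problem behind \cite{H} is to decide, for arbitrary polynomial maps $\pi_i$, when \eqref{form} is bounded on a product of Lebesgue spaces. The following is known.

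\begin{itemize}
\item When the fibres of all the $\pi_i$ are curves, Christ's method of refinements \cite{Ch98} determines the exponents up to the boundary. This is due to Tao and Wright \cite{TW} for $m=2$ and to Stovall \cite{St11} in general. For endpoints see \cite{CDSS,St10}. The operator $A$ falls outside this theory, since the fibres of $\pi_1$ are surfaces.
\item For fibres of any dimension, Gressman \cite{G1,G2} used Guth's visibility lemma \cite{Guth} to characterise the estimates which satisfy one particular scaling relation.
\item When \eqref{form} is replaced by a sum and the $\pi_i$ are linear, it suffices to test on subgroups \cite{BCCT,CDKSY}. Johnsrude \cite{J} has recently studied the nonlinear discrete problem by a reduction to linear inequalities over local fields.
\item Over finite fields the problem was raised for convolution with varieties by Carbery, Stones and Wright \cite{CSW}. They settled a number of model cases using exponential sums, and further classes are treated in \cite{KS}.
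\end{itemize}

Here the general problem is solved over finite fields and, up to an $\varepsilon$-loss, over fields of power series with large residue field. No new estimate over $\R$ is claimed (see Remark \ref{final}). The main result is Theorem \ref{main}. It is convenient to begin with what it gives for dilated averages. Throughout, $\F$ is a finite field, $L^p$ refers to normalised counting measure and $\ell^p$ to counting measure.

\begin{thm}\label{dilated}
Let $d\ge2$ and let $P$ be a polynomial curve with integer coefficients whose image in $\C^d$ lies in no affine hyperplane. The operator
\[
Af(x,r):=\frac1{|\F|}\sum_{t\in\F}f(x-rP(t)),\qquad (x,r)\in\F^d\times\F^\times,
\]
is bounded from $L^p$ to $L^q$, uniformly over all finite fields of sufficiently large characteristic, if and only if \eqref{sides} holds.
\end{thm}

The general statement requires some definitions. Let $k$ be a field. A \emph{variety} is an irreducible Zariski closed subset of an affine space over the algebraic closure $\bar k$. A \emph{datum} over $k$ consists of a non-empty algebraic set $M\subseteq\A^n$ and polynomial maps $\pi_i\colon\A^n\to\A^{n_i}$, $1\le i\le m$. The maps and the equations of $M$ have coefficients in $k$ and degree at most $\Delta\ge1$. The associated form is
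\[
\Lambda(f_1,\dots,f_m):=\sum_{z\in M(k)}\prod_{i=1}^m f_i(\pi_i(z)).
\]
Given exponents $1\le p_i\le\infty$ and a variety $V\subseteq M$, define
\[
\val(V):=\dim V-\sum_{i=1}^m\frac1{p_i}\dim\pi_i(V)\qquad\text{and}\qquad \phi:=\max_{V\subseteq M}\val(V).
\]
Points are varieties, so $\phi\ge0$. A variety with $\val(V)=\phi$ is called \emph{extremal}.

\begin{thm}\label{main}
Let $C_0:=(\Delta(m\Delta+1))^n\prod_{i=1}^m(16L_i)^{n_i}$, with $L_i$ as specified below.
\begin{enumerate}[i)]
\item For any datum over a finite field $\F$,
\begin{equation}\label{mainest}
|\Lambda(f_1,\dots,f_m)|\le C_0\,|\F|^{\phi}\prod_{i=1}^m\|f_i\|_{\ell^{p_i}},
\end{equation}
where $L_i:=\min\{n_i,\,1+\log_2|\F|\}$. No smaller exponent than $\phi$ is valid uniformly over the finite extensions of $\F$.
\item For any datum over any field, if $\phi=0$ then $|\Lambda(f_1,\dots,f_m)|\le C_0\prod_i\|f_i\|_{\ell^{p_i}}$, where $L_i:=n_i$.
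\end{enumerate}
\end{thm}

In particular, $C_0$ is bounded in terms of the degrees and dimensions alone. For linear data, part ii) recovers, up to the constant, the subspace criterion mentioned above. When the datum is defined over $\Z$, the answer can be read off from complex geometry.

\begin{cor}\label{integers}
Suppose the datum is defined over $\Z$ and compute $\phi$ over $\C$. Then \eqref{mainest} holds for all finite fields of sufficiently large characteristic, and no smaller exponent is valid even for prime fields. Hence, for $m=2$, the Radon transform
\[
Rf(y):=|\F|^{\,n_2-\dim M}\sum_{z\in M(\F):\ \pi_2(z)=y}f(\pi_1(z))
\]
is bounded from $L^p(\F^{n_1})$ to $L^q(\F^{n_2})$, uniformly over these fields, if and only if
\begin{equation}\label{codim}
\dim M-\dim V\ge\frac1p\codim\pi_1(V)+\frac1{q'}\codim\pi_2(V)
\end{equation}
for all complex varieties $V\subseteq M$. The set of such $(1/p,1/q)$ is a closed polygon with rational vertices.
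\end{cor}

For convolution operators far fewer test functions are needed. The next theorem settles the averaging problem of \cite{CSW} for every variety. By duality there is no loss in assuming $1/p+1/q\ge1$.

\begin{thm}\label{convolution}
Let $S\subseteq\A^d$ be defined over $\Z$ and let $1/p+1/q\ge1$. The operator $f\mapsto|\F|^{-\dim S}\sum_{s\in S(\F)}f(\,\cdot-s)$ is bounded from $L^p$ to $L^q$, uniformly over all finite fields of sufficiently large characteristic, if and only if
\[
\dim S-\dim B+\frac1{p'}\codim L\ge\frac1{q'}\codim(B+L)
\]
for all linear subspaces $L\subseteq\C^d$ and all complex varieties $B\subseteq S$.
\end{thm}

These are the conditions obtained by taking $f$ to be the characteristic function of a subspace.

Christ \cite{ChQ} has proposed that quasi-extremals of Radon-like transforms should be governed by algebraic sets of bounded complexity. The following is a statement of this kind for all data over finite fields.

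\begin{thm}\label{quasi}
Let $0<\varepsilon\le1$ and suppose non-zero functions $f_i\ge0$ satisfy
\[
\Lambda(f_1,\dots,f_m)\ge\varepsilon|\F|^\phi\prod_i\|f_i\|_{\ell^{p_i}}.
\]
If $|\F|\ge C\varepsilon^{-C}$, then at least half of the sum $\Lambda(f_1,\dots,f_m)$ is contributed by points lying on a union of extremal varieties of total degree at most $C\varepsilon^{-C}$.
\end{thm}

Condition \eqref{knapp} is absent from Theorem \ref{dilated} because a finite field has only one scale. It reappears over fields of power series, to which Theorem \ref{main} also applies. Let $\F_0$ be a finite field and let $\pi_i\colon\A^n\to\A^{n_i}$ be polynomial maps with coefficients in $\F_0[[\tau]]$. Working modulo $\tau^N$ and taking the coefficients of $1,\tau,\dots,\tau^{N-1}$ as coordinates gives the \emph{jet maps} $\pi_i^{[N]}\colon\A^{nN}\to\A^{n_iN}$ over $\F_0$. For a finite extension $\F$ of $\F_0$, equip $\mathcal O:=\F[[\tau]]$ with Haar probability measure and put $\delta:=|\F|^{-N}$. Let $B(\F,N)$ be the best constant in
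\[
\int_{\mathcal O^n}\prod_{i=1}^m|f_i(\pi_i(z))|\,\ud z\le B(\F,N)\prod_{i=1}^m\|f_i\|_{L^{p_i}(\mathcal O^{n_i})}
\]
for functions $f_i$ which are constant on balls of radius $\delta$.

\begin{thm}\label{jets}
The following are equivalent.
\begin{enumerate}[a)]
\item For every $N$ and every variety $V\subseteq\A^{nN}$ one has $\codim V\ge\sum_i p_i^{-1}\codim\pi_i^{[N]}(V)$.
\item For every $\varepsilon>0$, if $|\F|$ is sufficiently large then $B(\F,N)\le\delta^{-\varepsilon}$ for all $N$.
\end{enumerate}
\end{thm}

This may be viewed as a Tao--Wright theorem for fibres of arbitrary dimension, with subvarieties of jet spaces in place of Carnot--Carath\'eodory balls. Condition a) resembles Musta\c t\u a's description of the log canonical threshold \cite{Mus}.

The proofs use the polynomial method with multiplicities \cite{Dvir,DKSS,EOT}. The device of differentiating a polynomial until it no longer vanishes on a given variety, and then applying B\'ezout's theorem, comes from Faltings' product theorem \cite{Fal} and the study of Seshadri constants \cite{EKL}. The numbers $\lambda_j$ below are akin to the successive minima of Ambro and Ito \cite{AI}. Lemma \ref{visibility} plays the r\^ole of Guth's lemma, and its closest discrete predecessors are the choices of vanishing orders in work on multijoints by Zhang \cite{Zh} and by Tidor, Yu and Zhao \cite{TYZ}. Those arguments exploit transversality, which is a first-order property. The new feature here is that the lemma produces actual subvarieties, to which a nonlinear hypothesis can be applied.

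Section \ref{necessity} deals with necessary conditions and Section \ref{overview} outlines the method. The two main lemmas are proved in Sections \ref{bezoutsec} and \ref{vissec}, and are combined in Section \ref{proofsec} to give Theorems \ref{main} and \ref{jets}. Section \ref{quasisec} contains the proofs of Theorem \ref{quasi} and Corollary \ref{integers}. Theorems \ref{dilated} and \ref{convolution} are deduced in Section \ref{translation}.

\begin{notation}
The letter $C$ denotes a constant depending only on $\Delta$, $m$, $n$, the $n_i$ and the exponents. Write $c_i:=1/p_i$. The dimension of an image is that of its Zariski closure, and the degree of a variety is that of its projective closure. A point is identified with the variety it forms. The order of vanishing of a polynomial $Q$ at $x$ is $\ord_xQ$, and $\ord_WQ:=\min_{x\in W}\ord_xQ$. The Hasse derivative $\partial^{\beta}$ is defined by $\partial^\beta x^\alpha=\binom{\alpha}{\beta}x^{\alpha-\beta}$. In any characteristic, $\ord_xQ$ is the least $|\beta|$ for which $\partial^\beta Q(x)\neq0$, and $\ord_x\partial^\beta Q\ge\ord_xQ-|\beta|$.
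\end{notation}

\section{Necessary conditions}\label{necessity}

The Lang--Weil theorem \cite{LW} states that a variety $V$ defined over $\F$ has $|\F|^{\dim V}(1+O(|\F|^{-1/2}))$ points over $\F$. The implied constant depends only on the degree of $V$ and the ambient dimension.

\begin{lem}\label{lower}
For any datum over a finite field there is a sequence of finite extensions $\F$, with $|\F|\to\infty$, and non-zero characteristic functions $f_i$ such that
\[
\Lambda(f_1,\dots,f_m)\ge(1-o(1))\,|\F|^\phi\prod_i\|f_i\|_{\ell^{p_i}}.
\]
For a datum over $\Z$, with $\phi$ computed over $\C$, the same holds along a sequence of prime fields.
\end{lem}

\begin{proof}
Let $V$ be extremal and let $V_i$ be the closure of $\pi_i(V)$. These varieties are defined over some finite field. For $\F$ containing that field, let $f_i$ be the characteristic function of $V_i(\F)$. Then $\Lambda(f_1,\dots,f_m)\ge\#V(\F)$, and the Lang--Weil theorem gives the claim.

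For a datum over $\Z$, the Lefschetz principle shows that $V$ may be taken to be defined over a number field. For all but finitely many primes of that field, the reductions of $V$ and the $V_i$ are geometrically irreducible, with the same dimensions and with bounded degrees. Infinitely many of these primes have a prime residue field, and the same test functions apply there.
\end{proof}

This proves the sharpness assertions in Theorem \ref{main} and Corollary \ref{integers}.

For the dilated averages, take $V$ in \eqref{codim} to be a fibre of $\pi_2$. The three codimensions are $d+1$, $d-1$ and $d+1$, which gives the first condition in \eqref{sides}. For a fibre of $\pi_1$ they are $d$, $d$ and $d-1$, which gives the second. For the moment curve in the setting of Theorem \ref{jets}, take $N=d$ and let $V$ be defined by $t\equiv0\bmod\tau$ and $x_j\equiv0\bmod\tau^j$ for $1\le j\le d$. Then $\codim V=1+d(d+1)/2$ and both images have codimension $d(d+1)/2$, so a) implies \eqref{knapp}.

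\section{An overview of the method}\label{overview}

This section is for motivation only. Consider a grid $E=A_1\times\dots\times A_n$ with $\#A_1\ge\dots\ge\#A_n$. Given a large and highly divisible integer $D$, form the polynomial of degree $D$
\[
Q(x):=\prod_{j=1}^n\prod_{a\in A_j}(x_j-a)^{D/(n\#A_j)}.
\]
For $y\in E$, let $\lambda_j(y)$ be the least value of $D^{-1}(\ord_yQ-\ord_WQ)$ as $W$ ranges over the $j$-dimensional varieties through $y$. The best choice of $W$ lets the first $j$ coordinates vary, so $\lambda_j(y)$ is comparable to $1/\#A_j$. Thus $\prod_j\lambda_j(y)$ is comparable to $1/\#E$, and the size of $E$ is encoded by subvarieties through each of its points.

The proof of Theorem \ref{main} has three steps. First, every weighted finite set admits such an encoding (Lemma \ref{visibility}). Second, the encodings of the $f_i$ can be pulled back to $M$, where B\'ezout's theorem gives $\sum_z\prod_j\lambda_j(z)\le C$ (Lemma \ref{bezout}). Third, for each threshold $s$, the number of $j$ with $\lambda_j(z)\le s$ is the dimension of a subvariety of $M$, to which the definition of $\phi$ applies. Integrating with respect to $\ud s/s$ turns this inequality between dimensions into an inequality between products.

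The varieties which arise may have very large degree. No control on their degree is needed for Theorem \ref{main}, and it is recovered afterwards in Theorem \ref{quasi}.

\section{Multiplicity functions and B\'ezout's theorem}\label{bezoutsec}

\begin{dfn}\label{multdef}
A \emph{multiplicity function of degree $\kappa$} on $\A^n$ is a function $\nu$ from the varieties in $\A^n$ to a finite subset of $[0,\infty)$ with the following properties.
\begin{enumerate}[i)]
\item If $V\subseteq W$, then $\nu(V)\ge\nu(W)$.
\item There is an integer $D\ge1$ such that for every variety $W$ there is a polynomial $Q_W$ of degree at most $\kappa D$, not identically zero on $W$, with
\[
\ord_VQ_W\ge D\,(\nu(V)-\nu(W))\qquad\text{for all varieties }V\subseteq W.
\]
\end{enumerate}
\end{dfn}

\begin{lem}\label{examples}
\begin{enumerate}[i)]
\item Let $\mathcal L$ be a non-zero linear space of polynomials of degree at most $D$, and write $\ord_W\mathcal L:=\min\{\ord_WQ:0\ne Q\in\mathcal L\}$. Then $\nu_{\mathcal L}(W):=D^{-1}\ord_W\mathcal L$ is a multiplicity function of degree $1$ with values in $[0,1]$.
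\item If $k=\F$, let $\nu_\F(W):=|\F|^{-1}$ when $W$ is a point of $\F^n$, and $\nu_\F(W):=0$ otherwise. Then $\nu_\F$ is a multiplicity function of degree $1$.
\item If $\nu$ has degree $\kappa$ and $\pi$ is a polynomial map of degree at most $\Delta$, then $\pi^*\nu(W):=\nu(\overline{\pi(W)})$ is a multiplicity function of degree $\kappa\Delta$.
\item A sum of multiplicity functions is a multiplicity function, and the degrees add.
\end{enumerate}
\end{lem}

\begin{proof}
Monotonicity is clear in each case, so only the $Q_W$ need to be found.

For i), choose $Q\in\mathcal L$ and $x\in W$ with $\ord_xQ=\ord_W\mathcal L$. Choose $\beta$ with $|\beta|=\ord_W\mathcal L$ and $\partial^\beta Q(x)\ne0$, and take $Q_W:=\partial^\beta Q$. Then $\ord_VQ_W\ge\ord_V\mathcal L-|\beta|$.

For ii), take $D:=|\F|$. If $W$ is a point, let $Q_W:=1$. Otherwise some coordinate $x_a$ takes infinitely many values on $W$, and $Q_W:=x_a^{|\F|}-x_a$ is suitable.

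For iii), use $Q_{\overline{\pi(W)}}\circ\pi$ and the inequality $\ord_x(Q\circ\pi)\ge\ord_{\pi(x)}Q$.

For iv), note that $D$ can be replaced by any multiple, by raising the $Q_W$ to a power. One may therefore assume the summands have the same $D$ and multiply their polynomials. The product does not vanish identically on $W$ because $W$ is irreducible.
\end{proof}

Fix a multiplicity function $\nu$ and a variety $X$. For a variety $V\subseteq X$ and $\dim V<j\le\dim X$, define
\[
\lambda_j(V):=\min\{\nu(V)-\nu(W):V\subseteq W\subseteq X,\ \dim W=j\},
\]
where $W$ ranges over varieties. Any such $W$ contains varieties of every intermediate dimension which contain $V$. It follows that $\lambda_j(V)$ is non-decreasing in $j$.

\begin{lem}\label{bezout}
If $\nu$ has degree $\kappa$, then for each $0\le e\le\dim X$,
\[
\sum_{V\subseteq X:\ \dim V=e}\deg V\prod_{j=e+1}^{\dim X}\lambda_j(V)\le\kappa^{\dim X-e}\deg X .
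\]
\end{lem}

\begin{proof}
Two standard facts are used. Let $W$ be a variety of positive dimension and $Q$ a polynomial not identically zero on $W$. Write $W\cdot Q$ for the divisor of $Q|_W$, which is an effective cycle of dimension $\dim W-1$. Then
\begin{equation}\label{facts}
\deg(W\cdot Q)\le\deg W\deg Q,\qquad \mult_x(W\cdot Q)\ge\mult_xW\cdot\ord_xQ\quad(x\in W).
\end{equation}
Here degree and Hilbert--Samuel multiplicity are extended linearly to cycles. The first inequality is B\'ezout's theorem \cite[Theorem I.7.7]{Har}. The second is \cite[Theorems 14.7 and 14.9]{Mat}, applied to the local ring of $W$ at $x$.

Let $D$ and $Q_W$ be as in Definition \ref{multdef}. Define effective cycles $Z_j$ of dimension $j$, for $e\le j\le\dim X$, by $Z_{\dim X}:=X$ and
\[
Z_{j-1}:=\sum_Wn_W\,(W\cdot Q_W)\qquad\text{whenever }Z_j=\sum_Wn_WW.
\]
By \eqref{facts}, $\deg Z_e\le(\kappa D)^{\dim X-e}\deg X$.

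Let $V\subseteq X$ have dimension $e$. Choose a smooth point $x$ of $V$ such that every component of every $Z_j$ which passes through $x$ contains $V$. This is possible since there are only finitely many components. If $j>e$ and $W$ is a component of $Z_j$ through $x$, then
\[
\ord_xQ_W\ge\ord_VQ_W\ge D\lambda_j(V).
\]
Thus \eqref{facts} gives $\mult_xZ_{j-1}\ge D\lambda_j(V)\mult_xZ_j$. Since $\mult_xX\ge1$, it follows that
\[
\mult_xZ_e\ge D^{\dim X-e}\prod_{j=e+1}^{\dim X}\lambda_j(V).
\]
By the choice of $x$, the left-hand side is the coefficient of $V$ in $Z_e$. Multiplying by $\deg V$ and summing over $V$ completes the proof.
\end{proof}

\section{A discrete visibility lemma}\label{vissec}

Lemma \ref{bezout} with $e=0$ and $X=\A^n$ shows that $\sum_y\prod_j\lambda_j(y)\le1$ for every multiplicity function of degree $1$. The next lemma says that, up to a constant, this mass can be distributed among the points in any prescribed way.

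\begin{lem}\label{visibility}
Let $\mu$ be a probability measure with finite support $E\subseteq\bar k^n$, let $0<\theta\le1$ and put $L:=\min\{n,1+\log_2(1/\theta)\}$. There is a multiplicity function $\nu$ on $\A^n$, of degree $1$ and with values in $[0,1]$, such that
\[
\prod_{j=1}^n\max\{\lambda_j(y),\theta\}\ge(16L)^{-n}\mu(y)\qquad\text{for all }y\in E.
\]
Here the $\lambda_j$ are defined with $X=\A^n$.
\end{lem}

\begin{proof}
The function will be $\nu_{\mathcal L}$ for a suitable space $\mathcal L$.

\subsection*{Choose the vanishing orders.}
For a tuple $w=(w_y)_{y\in E}$ of non-negative integers, let $\mathcal L(D,w)$ be the space of polynomials of degree at most $D$ which vanish to order at least $w_y$ at each $y\in E$. Let $h(D,w)$ be its dimension and define
\[
F(D):=\max_w\ \frac{h(D,w)}{D^n}\prod_{y\in E}\Big(\frac{w_y}{D}\Big)^{\mu(y)}.
\]
If $h(D,w)>0$, then $w_y\le D$ for all $y$. Hence the maximum exists and $F(D)\le2^n$. Moreover $F(D)>0$ for $D\ge\#E$. There are therefore arbitrarily large $D$ with $0<F(D)$ and $F(2D)\le2F(D)$. Fix such a $D\ge n/\theta$ and a maximising $w$, and write $\mathcal L:=\mathcal L(D,w)$ and $h:=h(D,w)$. Note that $h>0$ and that every $w_y\ge1$.

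Multiplying a non-zero element of $\mathcal L$ by arbitrary polynomials of degree at most $D$ shows that $h(2D,w)\ge D^n/n!$. Consequently,
\[
2F(D)\ge F(2D)\ge\frac1{2^{n+1}n!}\prod_{y\in E}\Big(\frac{w_y}D\Big)^{\mu(y)},
\]
which is to say that
\begin{equation}\label{hbig}
h\ge\frac{D^n}{2^{n+2}n!}.
\end{equation}

\subsection*{There are many leading forms.}
Fix $y\in E$ and translate it to the origin. Let $\mathcal H$ be the space of homogeneous parts of degree $w_y$ of elements of $\mathcal L$. Let $w'$ be obtained from $w$ by increasing $w_y$ by one, so that $\dim\mathcal H=h-h(D,w')$. By maximality and Bernoulli's inequality,
\[
h(D,w')\le h\Big(1-\frac1{w_y+1}\Big)^{\mu(y)}\le h\Big(1-\frac{\mu(y)}{w_y+1}\Big).
\]
Hence
\begin{equation}\label{many}
(w_y+1)\dim\mathcal H\ge\mu(y)\,h.
\end{equation}
In particular $\mathcal H\ne0$, so $\ord_y\mathcal L=w_y$.

\subsection*{Subvarieties constrain the leading forms.}
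Let $\nu:=\nu_{\mathcal L}$ and $a_j:=D\lambda_j(y)$, so that $a_1\le\dots\le a_n=w_y\le D$. For each $j<n$, choose a $j$-dimensional variety $W_j$ through $y$ with $\ord_{W_j}\mathcal L=w_y-a_j$. Its tangent cone $C_j$ at $y$ is the common zero set of the lowest-degree homogeneous parts of the polynomials vanishing on $W_j$, and has dimension $j$. After a generic linear change of coordinates, for each $j<n$ no non-zero polynomial in $x_1,\dots,x_j$ vanishes on $C_j$.

Order monomials lexicographically with $x_n>\dots>x_1$. Let $x^\alpha$ be the largest monomial of some non-zero $H\in\mathcal H$, and let $H$ be the part of degree $w_y$ of $Q\in\mathcal L$. It is claimed that
\begin{equation}\label{partial}
\alpha_1+\dots+\alpha_j\le a_j\qquad\text{for }1\le j<n.
\end{equation}
Suppose this fails for some $j$ and put $\beta:=(0,\dots,0,\alpha_{j+1},\dots,\alpha_n)$. Then $|\beta|<w_y-a_j$, so $\partial^\beta Q$ vanishes on $W_j$. A monomial $x^{\alpha'}$ of $H$ contributes to $\partial^\beta H$ only if $\alpha'_l\ge\alpha_l$ for all $l>j$. Since $x^\alpha$ is the largest monomial, this forces $\alpha_l'=\alpha_l$ for all $l>j$. Thus $\partial^\beta H$ involves only $x_1,\dots,x_j$. It is non-zero, because the relevant binomial coefficients equal $1$. It is therefore the lowest-degree part of $\partial^\beta Q$ and vanishes on $C_j$. This contradicts the choice of coordinates and proves \eqref{partial}.

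The dimension of $\mathcal H$ equals the number of distinct largest monomials of its elements, and $\alpha_n$ is determined by $|\alpha|=w_y$. So $\dim\mathcal H$ is at most the number of $(\alpha_1,\dots,\alpha_{n-1})$ satisfying \eqref{partial}.

\subsection*{Count.}
Let $b_j:=\max\{a_j,\theta D\}$, so that $n\le\theta D\le b_j\le D$. Partition $\{1,\dots,n-1\}$ according to the interval $(2^{-l-1}D,2^{-l}D]$ which contains $b_j$. There are at most $L$ non-empty classes. If $J$ is the class with index $l$, then \eqref{partial} gives $\sum_{j\in J}\alpha_j\le2^{-l}D$. The number of choices of $(\alpha_j)_{j\in J}$ is thus at most
\[
\frac{(2^{-l}D+n)^{\#J}}{(\#J)!}\le\frac1{(\#J)!}\prod_{j\in J}3b_j .
\]
By the multinomial theorem, $(n-1)!\le L^{n-1}\prod_J(\#J)!$. Hence
\[
\dim\mathcal H\le\frac{(3L)^{n-1}}{(n-1)!}\prod_{j<n}b_j.
\]
Combining this with \eqref{hbig}, \eqref{many} and $w_y+1\le2b_n$ gives
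\[
\prod_{j=1}^n\frac{b_j}D\ge\frac{\mu(y)}{2^{n+3}\,n\,(3L)^{n-1}}\ge(16L)^{-n}\mu(y),
\]
as required.
\end{proof}

\section{The proof of the main estimate}\label{proofsec}

\begin{proof}[Proof (of Theorem \ref{main})]
One may assume that each $f_i$ is non-negative and finitely supported, with $\|f_i\|_{\ell^{p_i}}=1$. A factor with $p_i=\infty$ is at most $1$ and contributes nothing to $\val$, so in what follows $i$ runs only over indices with $p_i<\infty$. For these, $\mu_i:=f_i^{p_i}$ is a probability measure.

In case i) let $\theta:=|\F|^{-1}$. In case ii) choose $\theta>0$ smaller than every non-zero value of $(16n_i)^{-n_i}\mu_i$, for every $i$. Let $\nu_i$ be given by Lemma \ref{visibility} applied to $\mu_i$ and $\theta$, and write $\lambda_{i,j}$ for the associated numbers. Define
\[
\nu:=\nu_\F+\sum_i\pi_i^*\nu_i,
\]
omitting $\nu_\F$ in case ii). By Lemma \ref{examples}, this is a multiplicity function of degree $\kappa:=m\Delta+1$.

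Fix an irreducible component $X$ of $M$ and define $\lambda_j$ using $\nu$ and $X$. Let $z\in X\cap M(k)$ be a point with $\prod_if_i(\pi_i(z))\ne0$, and put $y_i:=\pi_i(z)$. For $s>0$ define
\[
N(s):=\#\{j:\lambda_j(z)\le s\},\qquad N_i(s):=\#\{j:\lambda_{i,j}(y_i)\le s\}.
\]
Since $\lambda_j(z)$ is non-decreasing in $j$, the number $N(s)$ is the largest dimension of a variety $W$ with $z\in W\subseteq X$ and $\nu(z)-\nu(W)\le s$. Let $W_s$ be such a variety of dimension $N(s)$. The numbers $N_i(s)$ have the analogous description.

Each summand of $\nu$ makes a non-negative contribution to $\nu(z)-\nu(W_s)$. Hence $\nu_i(y_i)-\nu_i(\overline{\pi_i(W_s)})\le s$, and so $\dim\pi_i(W_s)\le N_i(s)$. It follows that
\begin{equation}\label{slack}
g_z(s):=\phi+\sum_ic_iN_i(s)-N(s)\ge\phi-\val(W_s)\ge0 .
\end{equation}

Next, $N(s)=0$ for $s<\theta$. In case i) this holds because $\nu_\F(z)-\nu_\F(W)=\theta$ whenever $\dim W>0$. In case ii), Lemma \ref{visibility} and the choice of $\theta$ force every $\lambda_{i,j}(y_i)$ to exceed $\theta$. Thus $N_i(s)=0$ for $s<\theta$, and the claim follows from \eqref{slack} since $\phi=0$. Consequently,
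\[
\int_\theta^1N(s)\,\frac{\ud s}s=-\log\prod_j\min\{\lambda_j(z),1\}\ge-\log\prod_j\lambda_j(z).
\]
On the other hand, by Lemma \ref{visibility},
\[
\int_\theta^1N_i(s)\,\frac{\ud s}s=-\log\prod_j\max\{\lambda_{i,j}(y_i),\theta\}\le\log\frac{(16L_i)^{n_i}}{\mu_i(y_i)}.
\]
Put $G(z):=\int_\theta^1g_z(s)\,\ud s/s\ge0$ and $K:=\prod_i(16L_i)^{n_i}$. Integrating the definition of $g_z$ and using $c_i\le1$ yields the pointwise inequality
\begin{equation}\label{pointwise}
\prod_if_i(\pi_i(z))=\prod_i\mu_i(y_i)^{c_i}\le K\,\theta^{-\phi}e^{-G(z)}\prod_{j=1}^{\dim X}\lambda_j(z).
\end{equation}

Now sum \eqref{pointwise} over $z$, using Lemma \ref{bezout} with $e=0$, and then over $X$. By B\'ezout's inequality, the degrees of the components of $M$ sum to at most $\Delta^n$. Therefore
\[
\Lambda(f_1,\dots,f_m)\le K\theta^{-\phi}\kappa^n\Delta^n\le C_0\,\theta^{-\phi}.
\]
Since $\theta^{-\phi}$ equals $|\F|^\phi$ in case i) and $1$ in case ii), the theorem follows.
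\end{proof}

\begin{proof}[Proof (of Theorem \ref{jets})]
Suppose the $\pi_i$ have degree at most $\Delta$. Then so do the jet maps, which form a datum with $M=\A^{nN}$. Let $\phi_N$ be its exponent and put
\[
\psi_N:=\phi_N-nN+\sum_ic_in_iN=\max_V\Big(\sum_ic_i\codim\pi_i^{[N]}(V)-\codim V\Big).
\]
Condition a) says that $\psi_N\le0$ for all $N$. Identify functions which are constant on balls of radius $\delta$ with functions on $\F^{n_iN}$. Renormalising \eqref{mainest}, with $L_i\le1+\log_2|\F|$, gives
\[
B(\F,N)\le\Big((\Delta(m\Delta+1))^n\big(16(1+\log_2|\F|)\big)^{n_1+\dots+n_m}\Big)^N|\F|^{\psi_N}.
\]
The expression in the large brackets is independent of $N$, and is at most $|\F|^\varepsilon$ once $|\F|$ is large. Thus a) implies b).

Conversely, suppose $\psi_N>0$ for some $N$. By Lemma \ref{lower}, $B(\F,N)\ge(1-o(1))\delta^{-\psi_N/N}$ for a sequence of arbitrarily large fields $\F$. So b) fails for $\varepsilon<\psi_N/N$.
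\end{proof}

\section{Quasi-extremals and change of characteristic}\label{quasisec}

\begin{proof}[Proof (of Theorem \ref{quasi})]
Retain the normalisation and notation of the proof of Theorem \ref{main} i), and put $T:=\log(2C_0/\varepsilon)$. By \eqref{pointwise} and Lemma \ref{bezout}, the pairs $(X,z)$ with $G(z)>T$ contribute at most
\[
C_0e^{-T}|\F|^\phi\le\tfrac12\Lambda(f_1,\dots,f_m).
\]
It therefore suffices to cover the points with $G(z)\le T$, one component $X$ at a time.

Only finitely many tuples of dimensions are possible. Hence there is some $\gamma>0$, depending only on the dimensions and exponents, such that $\val(W)\le\phi-\gamma$ whenever $W$ is not extremal. Define $s_0$ by
\[
\log\frac1{2s_0}=\frac T\gamma+n\log2+1 .
\]
Then $1/s_0\le C\varepsilon^{-C}$, and by hypothesis one may assume $s_0\ge\theta$.

Suppose $G(z)\le T$ and measure subsets of $[s_0,1/2]$ using $\ud s/s$. By \eqref{slack}, the set of $s$ with $g_z(s)\ge\gamma$ has measure at most $T/\gamma$, and outside this set $W_s$ is extremal. The set of $s$ with $N(2s)\ne N(s)$ is covered by the intervals $[\lambda_j(z)/2,\lambda_j(z))$, so has measure at most $n\log2$. There is thus some $s\in[s_0,1/2]$ such that $V:=W_s$ is extremal and $N(2s)=\dim V$.

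If $V\subsetneq W\subseteq X$, then $\nu(z)-\nu(W)>2s$, whereas $\nu(z)-\nu(V)\le s$. Hence $\lambda_j(V)\ge s_0$ for all $j>\dim V$. By Lemma \ref{bezout}, the varieties with this last property have total degree at most $(n+1)(\kappa/s_0)^n\deg X$. Since $z\in V$, this completes the proof.
\end{proof}

\begin{proof}[Proof (of Corollary \ref{integers})]
Write $\phi_0$ for the exponent computed over $\C$ and $\phi_\ell$ for that computed over $\bar\F_\ell$. By Theorem \ref{main} and Lemma \ref{lower}, the first assertion follows once it is shown that $\phi_\ell\le\phi_0$ for all large primes $\ell$. Both are convex, piecewise affine functions of $(c_1,\dots,c_m)\in[0,1]^m$. It suffices to prove the inequality at the finitely many vertices of the polytopes on which $\phi_0$ is affine, so the exponents may be regarded as fixed.

Apply Theorem \ref{quasi} with $\varepsilon=1/2$ to the functions from Lemma \ref{lower}. This shows that over $\bar\F_\ell$ there is an extremal variety $V$ whose degree is bounded independently of $\ell$. The closures of the $\pi_i(V)$ then also have bounded degree, and all these varieties are cut out by polynomials of degree at most some $C$.

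For integers $e,e_1,\dots,e_m$, consider the following statement: there are algebraic sets $V\subseteq M$ and $V_i\supseteq\pi_i(V)$, defined by polynomials of degree at most $C$, with $\dim V\ge e$ and $\dim V_i\le e_i$. This is a first-order sentence in the language of rings, and only finitely many such sentences are relevant. By the Lefschetz principle, for all large $\ell$ each of them holds over $\bar\F_\ell$ if and only if it holds over $\C$. If it holds over $\C$, then a component of $V$ of top dimension shows that $\phi_0\ge e-\sum_ic_ie_i$. Hence $\phi_\ell\le\phi_0$.

For the Radon transform, let $(p_1,p_2)=(p,q')$. By duality, the norm of $R$ equals the best constant for $\Lambda$ multiplied by $|\F|^{n_1/p+n_2/q'-\dim M}$. It is therefore uniformly bounded if and only if $\phi_0\le\dim M-n_1/p-n_2/q'$, which is \eqref{codim}. Only finitely many distinct inequalities occur in \eqref{codim}, and they have integer coefficients.
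\end{proof}

\section{Translation-invariant operators}\label{translation}

In this section all varieties are complex. Suppose $M=\A^d\times U$, where $U$ is an affine algebraic set, and that the maps have the form
\[
\pi_i(x,u)=(x+\Gamma_i(u),\rho_i(u)).
\]
Here $\Gamma_i$ and $\rho_i$ are polynomial maps, and $\rho_i$ may be absent. The group $\C^d$ acts on $M$ by translation in $x$, and the effect on each $\pi_i(V)$ is again a translation. The following argument is modelled on the proof of Borel's fixed point theorem.

\begin{prop}\label{subspace}
There are an extremal variety $V$ and a linear subspace $L\subseteq\C^d$ such that $V$ is invariant under translation by $L$ and $\dim V=\dim L+\dim B$, where $B$ is the closure of the projection of $V$ to $U$.
\end{prop}

\begin{proof}
A closed subgroup of $\C^d$ in the Zariski topology is a linear subspace. Choose an extremal $V$ whose stabiliser $L$ has the largest possible dimension. It suffices to show that every fibre $V_u:=\{x:(x,u)\in V\}$ has dimension at most $\dim L$. Suppose instead that $\dim V_{u_0}>\dim L$.

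Translations extend to the projective completion of the ambient affine space. They therefore act on the Hilbert scheme containing the closure of $V$, which is projective. Let $O$ be the orbit of $V$. It is isomorphic to $\C^d/L$, and so is affine. The subschemes in $\overline O$ which contain the point $(0,u_0)$ form a projective set. This set has positive dimension, since it includes the translates of $V$ by elements of $-V_{u_0}$. It cannot lie in $O$, so it contains some $Y\in\overline O\setminus O$. The orbit of $Y$ has smaller dimension than $O$, and hence the stabiliser $L'$ of $Y$ has larger dimension than $L$.

Let $V'$ be an irreducible component of the affine part of $Y$, which is non-empty because it contains $(0,u_0)$. Since $L'$ is connected, it preserves $V'$. It remains to show that $V'$ is extremal, as this contradicts the choice of $V$.

Let $\mathcal V$ be the affine part of the universal family over $\overline O$. It is flat over $\overline O$, so each of its components dominates $\overline O$. Its restriction to $O$ is an image of $\C^d\times V$. Therefore $\mathcal V$ is irreducible and lies in $\overline O\times M$. By flatness, every component of every fibre has dimension $\dim V$. Thus $V'\subseteq M$ and $\dim V'=\dim V$.

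Finally, consider the map $\mathcal V\to\overline O\times\A^{n_i}$ induced by $\pi_i$. Its generic fibre has dimension $\dim V-\dim\pi_i(V)$, so every component of every fibre has at least this dimension. Applying this at a general point of $V'$ gives $\dim\pi_i(V')\le\dim\pi_i(V)$. Hence $\val(V')\ge\val(V)$, as required.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{convolution})]
Take $U=S$, $\pi_1(x,s)=x$ and $\pi_2(x,s)=x+s$, with $c_1=1/p\ge c_2=1/q'$. The condition in the theorem is \eqref{codim} for the varieties $L\times B$. By Corollary \ref{integers}, it suffices to show that one of these is extremal.

Let $V$, $L$ and $B$ be as in Proposition \ref{subspace}. The closure of $\pi_i(V)$ is invariant under $L$, so its dimension is $\dim L+e_i$, where $e_i$ is the dimension of its image in $\C^d/L$. Since $s=\pi_2(x,s)-\pi_1(x,s)$, one has $\dim(B+L)\le\dim L+e_1+e_2$. Using $c_1\ge c_2$,
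\begin{align*}
\val(L\times B)&=\dim V-c_1\dim L-c_2\dim(B+L)\\
&\ge\dim V-c_1(\dim L+e_1)-c_2(\dim L+e_2)=\val(V).\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof (of Theorem \ref{dilated})]
Take $U=\{(r,t):r\ne0\}$, realised as a closed set by adjoining the variable $1/r$. Necessity was shown in Section \ref{necessity}. The region \eqref{sides} is the convex hull of $(0,0)$, $(0,1)$, $(1,1)$ and $\big(\frac{d+1}{3d-1},\frac{d-1}{3d-1}\big)$. The estimate is trivial at the first three points. By interpolation it suffices to treat the fourth, where
\[
c_1=\frac{d+1}{3d-1},\qquad c_2=\frac{2d}{3d-1}.
\]
For these exponents, \eqref{codim} reads $(3d-1)\phi\le2d-2$.

Let $V$, $L$ and $B$ be as in Proposition \ref{subspace}. Write $g:=\dim L$, $b:=\dim B\le2$ and $\dim\pi_i(V)=g+e_i$, so that $e_i\ge0$. Then
\[
(3d-1)\phi=(3d-1)b-(d+1)e_1-2de_2-2g.
\]
The fibres of $\pi_2$ are lines, so $e_2$ equals $b$ or $b-1$. If $e_2=b$, then the right-hand side is at most $(d-1)b\le2d-2$.

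Suppose $e_2=b-1$, so that $V$ is a union of fibres of $\pi_2$ and
\begin{equation}\label{last}
(3d-1)\phi=(d-1)b+2d-(d+1)e_1-2g.
\end{equation}
If $g=d$, this is at most $2d-2$. If $g<d$, then $P$ projects to a curve $\mathcal C\subseteq\C^d/L$ whose closure lies in no affine hyperplane, and so $e_1\ge1$. The right-hand side of \eqref{last} is then at most $2d-2$ unless $b=2$ and $e_1=1$.

In that remaining case, $r$ takes all but finitely many values on $V$. Moreover, the curves $x-r\mathcal C$ with $(x,r)\in\pi_2(V)$ all have the same closure. Hence the closure of $\mathcal C$ is preserved by a map $v\mapsto\rho v+a$, where $\rho\ne0$ is not a root of unity. The iterates of a point under this map are collinear, and are distinct unless the point is fixed. So the closure of $\mathcal C$ is a line and $g=d-1$. The right-hand side of \eqref{last} now equals $d-1$, which completes the proof.
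\end{proof}

\section{A final remark}

\begin{rmk}\label{final}
The argument does not extend to $\R$ or $\mathbb Q_p$, and the Euclidean problem for fibres of arbitrary dimension is not settled here. The proof of Theorem \ref{jets} depends on the fact that the digits of $\pi_i(z)$ are polynomials of bounded degree in the digits of $z$. Carrying destroys this property. For a fixed field $\F((\tau))$ the method also loses a factor $\delta^{-\varepsilon}$, with $\varepsilon$ of order $\log\log|\F|/\log|\F|$, and it is natural to ask whether this can be removed. Theorem \ref{convolution} suggests a further question over $\R$: for $1/p+1/q\ge1$, is the boundedness of convolution with a smooth measure on an algebraic submanifold always decided by testing on ellipsoids?
\end{rmk}

\end{document}
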